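\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\title{The higher-order Cheeger constant of an $n$-vertex graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
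\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\maketitle

\begin{abstract}
For a weighted graph $G$, let $\varphi_k(G)$ be the least $\phi$ such
that $G$ has $k$ disjoint vertex sets of conductance at most $\phi$, and
let $\lambda_k(G)$ be the $k$th normalized Laplacian eigenvalue.
The worst ratio $\varphi_k/\sqrt{\lambda_k}$ was recently shown to be of
order $\sqrt{\log k}$, but the known extremal graphs are much larger than $k$.
We prove that every graph on $n\ge2$ vertices satisfies
\[
          \varphi_k(G)\le C(\log n)^{1/4}\sqrt{\lambda_k(G)}
          \qquad\text{for all }k,
\]
and that a fixed power of $\log n$ is necessary.
The lower bound comes from a new short code: a graph with
$2^{(\log k)^{O(1)}}$ vertices that has $k$ small eigenvalues and expands
like the noisy hypercube down to sets of measure $1/k$. The exponent is
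independent of the noise rate. The code is built by recursive composition
of linear lossless expanders. It also gives unique games on $n$ variables
with value $o(1)$ and semidefinite value $1-(\log n)^{-\Omega(1)}$.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Throughout, $G=(V,w)$ is a finite graph with symmetric nonnegative weights.
Loops are permitted, and each degree $d_v=\sum_uw_{uv}$ is positive.
Put $\vol(S)=\sum_{v\in S}d_v$ and $w(S,T)=\sum_{u\in S,v\in T}w_{uv}$.
The conductance of a nonempty set and the $k$-way conductance of $G$ are
\[
 \varphi(S)=\frac{w(S,V\setminus S)}{\vol(S)},\qquad
 \varphi_k(G)=\min_{S_1,\ldots,S_k}\ \max_i\varphi(S_i),
\]
where $S_1,\ldots,S_k$ are nonempty and pairwise disjoint.
The normalized Laplacian has eigenvalues
$0=\lambda_1(G)\le\lambda_2(G)\le\cdots$.

The higher-order Cheeger inequality of Lee, Oveis Gharan, and
Trevisan~\cite{LOT} states that
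$\lambda_k/2\le\varphi_k\le O(k^2)\sqrt{\lambda_k}$.
Both \cite{LOT} and Louis, Raghavendra, Tetali, and Vempala~\cite{LRTV}
reduce the factor to $O(\sqrt{\log k})$ if $\Omega(k)$ sets suffice.
Li~\cite{Li} removed this loss in the number of sets, proving
\begin{equation}\label{eq:li}
              \varphi_k(G)\le C\sqrt{\lambda_k(G)\log(k+1)}.
\end{equation}
According to \cite{Li}, Lau found the same bound independently.
The noisy hypercube attains \eqref{eq:li} up to a constant.

That example has $2^k$ vertices. It therefore says nothing about a graph
with many small eigenvalues relative to its size, such as $k=n^{\Omega(1)}$
on $n$ vertices. This is the range that governs the subexponential
algorithm of Arora, Barak, and Steurer~\cite{ABS} for small-set expansion
and unique games. They find, in a regular graph, a set of at most
$n/k^{\Omega(1)}$ vertices with conductance
$O(\sqrt{\lambda_k\log n/\log k})$. Their bound improves as $k$ grows, but
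it gives up a power of $k$ in the size of the set.
For $k=n^{\Omega(1)}$ sets, \eqref{eq:li} loses a factor $\sqrt{\log n}$.

We study the best constant for a given number of vertices,
\[
 \Phi(n,k)=\sup\Bigl\{\varphi_k(G)/\sqrt{\lambda_k(G)}:\
                      k\le|V(G)|\le n,\ \lambda_k(G)>0\Bigr\}.
\]

\begin{theorem}\label{thm:main}
There are absolute constants $C,c>0$ with the following properties.
Every weighted graph on $n\ge2$ vertices satisfies
\begin{equation}\label{eq:main}
       \varphi_k(G)\le C(\log n)^{1/4}\sqrt{\lambda_k(G)}
       \qquad(1\le k\le n).
\end{equation}
For all integers $2\le k\le n/2$,
\begin{equation}\label{eq:two-sided}
 c\min\bigl\{\sqrt{\log k},(\log n)^{c}\bigr\}\le\Phi(n,k)
       \le C\min\bigl\{\sqrt{\log k},(\log n)^{1/4}\bigr\}.
\end{equation}
\end{theorem}

So $\sqrt{\log k}$ is the true order for $k$ up to
$\exp((\log n)^{2c})$, and it is no longer the true order once $\log k$ is
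much larger than $\sqrt{\log n}$. The worst loss on $n$ vertices is
$(\log n)^{\Theta(1)}$. We do not determine the exponent, and the value of
$c$ given by our proof is very small.

The lower bound needs a substitute for the noisy hypercube with far fewer
vertices. Write $\mu(S)=|S|/|V|$.

\begin{theorem}\label{thm:code}
There is an absolute constant $C$ such that, for every integer $t\ge2$ and
every $0<\eps\le1$, some weighted Cayley graph $G$ of a vector space over
$\F_2$ has at most $2^{t^C}$ vertices, satisfies $\lambda_{2^t}(G)\le\eps$,
and has
\begin{equation}\label{eq:profile}
       1-\varphi(S)\le2\max\{\mu(S),2^{-t}\}^{\eps/20}
       \qquad\text{for all nonempty }S.
\end{equation}
\end{theorem}

The closest earlier construction is the short code of Barak, Gopalan,
H\aa stad, Meka, Raghavendra, and Steurer~\cite{BGHMRS}. Its vertices are the
binary polynomials of degree about $\log(1/\eps)$ in $t$ variables, so the
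exponent of $t$ in $\log n$ grows with $1/\eps$. The Cheeger problem requires
$\eps$ of order $1/t$. There the short code has $\log n=t^{\Theta(\log t)}$ and
yields only $\max_k\Phi(n,k)\ge\exp(\Omega(\sqrt{\log\log n}))$.
The point of Theorem~\ref{thm:code} is that one exponent serves for all $\eps$.

The same issue arises for the standard semidefinite relaxation of unique
games. Gupta and Talwar~\cite{GT} satisfy most constraints of an
$n$-variable game of value $1-o(1/\log n)$. In the other direction,
Khot and Vishnoi~\cite{KV} gave games of value $o(1)$ and semidefinite value
$1-(\log\log n)^{-\Omega(1)}$. The short code narrowed the distance between
these two scales~\cite[Theorem~2]{BGHMRS}, without reaching a power of
$\log n$. Our graphs reach it.

\begin{corollary}\label{cor:games}
There is an absolute constant $c>0$ such that, for all large $n$, some unique
game with at most $n$ variables has value at most $\exp(-(\log n)^c)$ and
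semidefinite value at least $1-(\log n)^{-c}$.
\end{corollary}

\subsection{Proof overview}

\paragraph{Partitioning in two stages.}
The spectral embedding places total mass $k$ on the vertices, and we want
sparse cuts of bounded mass. The heat-kernel argument of \cite{ABS} produces
pieces of mass $M$ at conductance $O(\sqrt{\lambda_k\log n/\log M})$.
Gaussian rounding inside such a piece costs $O(\sqrt{\lambda_k\log M})$,
whatever the value of $k$. The second stage uses the original embedding, so
the two costs add. They balance at $\log M=\sqrt{\log n}$.

\paragraph{The exact count.}
This gives a constant fraction of $k$ sets. To obtain all $k$, we take a
largest family of disjoint sets below a fixed conductance threshold, and make
each set stable in the sense of \cite{Li,Lau}. If their local eigenvalues
account for $k$ dimensions, we split the sets. If not, the two-stage partition
produces a larger family.

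\paragraph{Testing short lists.}
As in \cite{BGHMRS}, Theorem~\ref{thm:code} reduces to a testing problem.
Let $A$ be a subset of $\F_p^t$, and record its image modulo two under each of
$t^{O(1)}$ linear maps of bounded rank. If all these images are small, we need
them to be the images of one small set. A single map carries only an inverse
polynomial share of the test, so this must hold even when the images are larger
than the number of maps. Lossless expanders supply maps that work in this range.
We use them to replace a space of dimension $N$ by spaces of dimension
$N^{4/5}$, and repeat until the dimension is bounded. The scheme is modeled on
the sum-check protocol~\cite{LFKN} and on proof composition~\cite{AS}.

\medskip
Section~\ref{sec:preliminaries} collects the tools for the upper bound, which
is proved in Sections~\ref{sec:partition} and~\ref{sec:count}.
Sections~\ref{sec:lists} and~\ref{sec:composition} solve the testing problem,
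and Section~\ref{sec:lower} derives the lower bounds.

\section{Notation and preliminaries}\label{sec:preliminaries}

Logarithms are natural unless a base is shown. A sum over $\{u,v\}$ runs over
unordered pairs of distinct vertices. For $f:V\to\R$, put
\[
 \norm f_d^2=\sum_vd_vf(v)^2,\quad
 \En(f)=\sum_{\{u,v\}}w_{uv}(f(u)-f(v))^2,\quad
 \TV(f)=\sum_{\{u,v\}}w_{uv}|f(u)-f(v)|.
\]
A subscript $S$ on $\En$ or $\TV$ restricts the sum to pairs inside $S$.

\paragraph{Level sets.}
If $g\ge0$ is nonzero, then integration over its superlevel sets gives a
nonempty $T\subseteq\supp g$ with $\varphi(T)\le\TV(g)/\sum_vd_vg(v)$.
By Cauchy--Schwarz,
\begin{equation}\label{eq:variation}
                       \TV(f^2)\le\sqrt{2\En(f)}\,\norm f_d.
\end{equation}
Hence the support of a nonzero $f\ge0$ contains a set of conductance at most
$\sqrt{2\En(f)}/\norm f_d$. We call this step \emph{sweeping}.

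\paragraph{Stable sets.}
The \emph{local graph} on $S$ is obtained by turning the edges that leave $S$
into loops. It has the original degrees and energy $\En_S$. We denote its
conductance by $\varphi_S(T)=w(T,S\setminus T)/\vol(T)$.
Following \cite{Li}, call a nonempty set $S$ \emph{$\tau$-stable} if
\begin{equation}\label{eq:stable}
     w(T,V\setminus S)\le\tau\vol(T)+w(T,S\setminus T)\qquad(T\subseteq S).
\end{equation}
The next lemma is taken from \cite[Section~3]{Li}, which builds on
\cite{Lau}.

\begin{lemma}\label{lem:stable}
Every set of conductance at most $\tau$ contains a $\tau$-stable set.
If $S$ is $\tau$-stable, then $\varphi(T)\le\tau+2\varphi_S(T)$ for all
nonempty $T\subseteq S$, and every $g\ge0$ satisfies
\begin{equation}\label{eq:boundary}
 \sum_{v\in S}w(v,V\setminus S)g(v)\le\tau\sum_{v\in S}d_vg(v)+\TV_S(g).
\end{equation}
\end{lemma}

\begin{proof}
Among the nonempty subsets of the given set, let $S$ minimize
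$w(S,V\setminus S)-\tau\vol(S)$. The minimum is at most zero, so the empty set
is no better. The fact that $S\setminus T$ is no better is \eqref{eq:stable}.
Adding $w(T,S\setminus T)$ to both sides bounds $\varphi(T)$. Applying
\eqref{eq:stable} to $T=S\cap\{g>r\}$ and integrating in $r$ gives
\eqref{eq:boundary}.
\end{proof}

\section{Partitioning in two stages}\label{sec:partition}

Fix $n\ge2$ and put $b=\sqrt{\log(n+1)}\ge1$.

\begin{definition}
An \emph{embedded graph} is a nonempty set $U$ of at most $n$ vertices, with
masses $m_v>0$, symmetric edge weights $c_{uv}\ge0$, and unit vectors $a_v$,
such that
\begin{equation}\label{eq:embedded}
   \sum_{u\ne v}c_{uv}\le m_v\quad(v\in U),\qquad
   \sum_{v\in U}m_v\ip{a_v}{x}^2\le\norm x^2\quad\text{for all }x.
\end{equation}
Its \emph{stretch} is
$m(U)^{-1}\sum_{\{u,v\}\subset U}c_{uv}\norm{a_u-a_v}^2$.
\end{definition}

Every nonempty subset of $U$ is again an embedded graph. We add loops so that
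the degrees are $m_v$. Within this section, norms and energies refer to $m$
and $c$.

The first stage is the argument of \cite{ABS}, with mass in place of volume.

\begin{lemma}[Heat kernel]\label{lem:heat}
An embedded graph of stretch at most $\lambda$, where $\lambda>0$, has a
nonempty subset $T$ with $m(T)\le16e^{2b}$ and
$c(T,U\setminus T)\le\sqrt{14\lambda b}\,m(T)$.
\end{lemma}

\begin{proof}
If $m(U)\le1$, take $T=U$. Otherwise let
$\Delta f(v)=m_v^{-1}\sum_uc_{uv}(f(v)-f(u))$. The operators $e^{-r\Delta}$ are
Markov and self-adjoint in $L^2(m)$. Put $r_0=b/\lambda$ and $\rho=e^{-b}/2$.
The spectral theorem and Jensen's inequality, applied to the coordinates of
$a$ together, give
\[
 \sum_vm_v\ip{a_v}{(e^{-r_0\Delta}a)(v)}\ge e^{-r_0\lambda}m(U)=2\rho\,m(U).
\]
Each inner product is at most one, so the vertices of mass below $\rho/n$
contribute at most $\rho\le\rho\,m(U)$. Some vertex $z$ with $m_z\ge\rho/n$
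therefore has inner product at least $\rho$.

Let $h_r=e^{-r\Delta}(\one_z/m_z)$ and $H(r)=\norm{h_r}_m^2$. Then $h_r\ge0$ and
$\sum_vm_vh_r(v)=1$. By Cauchy--Schwarz and \eqref{eq:embedded},
\[
       \rho\le\sum_vm_vh_{r_0}(v)\ip{a_z}{a_v}\le\sqrt{H(r_0)}.
\]
Also $H(0)\le n/\rho$ and $H'(r)=-2\En(h_r)\le0$. Thus some $r\in[0,r_0]$ has
$H(r)\ge\rho^2$ and
\[
 \frac{2\En(h_r)}{H(r)}\le\frac{\log(n/\rho^3)}{r_0}
      \le\frac{\lambda(b^2+3b+3\log2)}b\le7\lambda b.
\]
Set $f=\max\{h_r-H(r)/4,0\}$. Its support has mass at most
$4/H(r)\le16e^{2b}$. From $f^2\ge h_r^2-H(r)h_r/2$ we get
$\norm f_m^2\ge H(r)/2$, while $\En(f)\le\En(h_r)$. Sweeping $f$ finishes the
proof.
\end{proof}

The second stage is a form of Gaussian threshold rounding; compare
\cite{CMM,LRTV}. Its cost depends only on the total mass.

\begin{lemma}[Gaussian rounding]\label{lem:gaussian}
An embedded graph of stretch at most $\lambda$ and mass at most $M$, where
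$M\ge2$, has a nonempty subset $T$ with $m(T)\le68$ and
$c(T,U\setminus T)\le16\sqrt{\lambda\log M}\,m(T)$.
\end{lemma}

\begin{proof}
Let $g$ be a standard Gaussian vector and $\beta=\sqrt{8\log M}$. Put
$f(v)=\exp(\beta\ip g{a_v}-\beta^2)$ and $B=\{v:f(v)>1\}$. Then
$\Ex f(v)^2=1$ and
\[
 \Ex(f(u)-f(v))^2=2-2e^{-\beta^2\norm{a_u-a_v}^2/2}
                     \le\beta^2\norm{a_u-a_v}^2.
\]
Let $\psi=\max\{f-1,0\}$ when $m(B)\le68$, and $\psi=0$ otherwise. We have
$\Ex\En(\psi)\le\beta^2\lambda m(U)$.

Fix $v$, and reweight the Gaussian measure by the density $f(v)^2$. This shifts
the mean of $g$ to $2\beta a_v$. Under the new measure, $f(v)\ge2$ with
probability at least $1/2$. A vertex $u$ with $\ip{a_u}{a_v}\le1/4$ lies in $B$
with probability at most $e^{-\beta^2/8}=1/M$. The other vertices have total
mass at most $16$, by \eqref{eq:embedded}. So $m(B)$ has mean at most $17$, and
exceeds $68$ with probability at most $1/4$. When $f(v)\ge2$ and $m(B)\le68$,
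we have $\psi(v)^2\ge f(v)^2/4$. Under the original measure, therefore,
$\Ex\psi(v)^2\ge1/16$.

It follows that some outcome has $\psi\ne0$ and
$\En(\psi)\le16\beta^2\lambda\norm\psi_m^2$. Sweep this function.
\end{proof}

\begin{proposition}\label{prop:packing}
An embedded graph of stretch at most $\lambda$, where $\lambda>0$, has a family
$\mathcal T$ of disjoint nonempty subsets, each of mass at most $68$, with
\[
 \sum_{T\in\mathcal T}m(T)\ge\frac{m(U)}4,\qquad
 \sum_{T\in\mathcal T}c(T,U\setminus T)\le112\sqrt{\lambda b}\,m(U).
\]
\end{proposition}

\begin{proof}
As long as the remaining vertices carry more than half of the mass, they form
an embedded graph of stretch at most $2\lambda$. Apply Lemma~\ref{lem:heat} to
it and remove the resulting set. We obtain disjoint sets $B_i$ of mass at most
$M=16e^{2b}$ that cover at least half of the mass. An edge leaving one of these
sets was cut when its first endpoint was removed, and it leaves at most two of
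them. Hence
\[
          \sum_ic(B_i,U\setminus B_i)\le2\sqrt{28\lambda b}\,m(U).
\]

Let $\theta_i$ be the stretch of $B_i$, so that
$\sum_i\theta_im(B_i)\le\lambda m(U)$. Run the same procedure inside each $B_i$
with Lemma~\ref{lem:gaussian}, and let $\mathcal T$ consist of all the sets
removed. They cover at least half of the mass of each $B_i$. Since
$\log M\le5b$, their boundaries inside the sets $B_i$ have total weight at most
\[
 \sum_i32\sqrt{2\theta_i\log M}\,m(B_i)\le32\sqrt{10\lambda b}\,m(U),
\]
by Cauchy--Schwarz. Finally, $2\sqrt{28}+32\sqrt{10}<112$.
\end{proof}

\section{A largest family and exactly \texorpdfstring{$k$}{k} sets}
\label{sec:count}

\begin{proof}[Proof of \eqref{eq:main}]
Write $\lambda=\lambda_k(G)$. When $\lambda=0$, there are $k$ connected
components and $\varphi_k=0$. Assume $\lambda>0$, and put
\[
                 \tau=4000\sqrt{\lambda b},\qquad K=16\cdot68.
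\]
By \cite{LOT}, or by \eqref{eq:li}, there is an absolute constant $C_1$ such
that $\varphi_j\le C_1\sqrt{\lambda_j}$ in every weighted graph, for all $j\le K$.

Let $(S_i)_{i\in I}$ be a family of disjoint nonempty sets of conductance at most
$\tau$, with $|I|$ as large as possible. By Lemma~\ref{lem:stable} we may take
every $S_i$ to be $\tau$-stable. Let $r_i$ count the eigenvalues of the local
graph on $S_i$ that are at most $64\lambda$. Then $S_i$ contains
$\min\{r_i,K\}$ disjoint sets of local conductance at most $8C_1\sqrt\lambda$.
In $G$ these have conductance at most $\tau+16C_1\sqrt\lambda$. It is therefore
enough to prove that $\sum_i\min\{r_i,K\}\ge k$.

Suppose not. Put $I_0=\{i:r_i<K\}$ and $I_1=I\setminus I_0$. Then
\begin{equation}\label{eq:deficit}
                   \ell:=k-\sum_{i\in I_0}r_i>K|I_1|.
\end{equation}
Let $R=V\setminus\bigcup_{i\in I_0}S_i$. We will find at least $\ell/K$ disjoint
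subsets of $R$ of conductance at most $\tau$. By \eqref{eq:deficit}, these and
the sets indexed by $I_0$ form a family of more than $|I|$ sets, which is the
required contradiction.

\paragraph{An embedding concentrated on $R$.}
In the span of the first $k$ eigenfunctions of the random-walk Laplacian, every
$f$ satisfies $\En(f)\le\lambda\norm f_d^2$. For each $i\in I_0$, require
$f|_{S_i}$ to be orthogonal to the first $r_i$ local eigenfunctions. These
conditions leave room for orthonormal functions $f_1,\ldots,f_\ell$, and each of
them satisfies $64\lambda\norm{\one_{S_i}f_j}_d^2\le\En_{S_i}(f_j)$ for
$i\in I_0$. Put $y_v=(f_1(v),\ldots,f_\ell(v))$ and $g(v)=\norm{y_v}^2$. Then
\begin{equation}\label{eq:mass}
 \sum_vd_vg(v)=\ell,\qquad\sum_{v\notin R}d_vg(v)\le\frac\ell{64},\qquad
 \TV(g)\le\ell\sqrt{2\lambda}.
\end{equation}
The last bound is \eqref{eq:variation} for $\sqrt g$, whose energy is at most
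$\sum_j\En(f_j)\le\ell\lambda$.

On $U=\{v\in R:y_v\ne0\}$, define
\[
 m_v=d_vg(v),\qquad c_{uv}=w_{uv}\min\{g(u),g(v)\},\qquad a_v=y_v/\norm{y_v}.
\]
Orthonormality gives \eqref{eq:embedded}, and $\ell/2\le m(U)\le\ell$. The identity
\[
 \norm{y_u-y_v}^2=(\norm{y_u}-\norm{y_v})^2+\norm{y_u}\norm{y_v}\norm{a_u-a_v}^2
\]
shows that the stretch is at most $\ell\lambda/m(U)\le2\lambda$. Let $\mathcal T$
be the family from Proposition~\ref{prop:packing}. Its total mass is at least
$\ell/8$.

\paragraph{Conductance in $G$.}
For an edge from $u\in T$ to $v\notin T$, write
$g(u)=\max\{g(u)-g(v),0\}+\min\{g(u),g(v)\}$. Summing over $T\in\mathcal T$ gives
\[
 \sum_{T\in\mathcal T}\TV(\one_Tg)
 \le\TV(g)+\sum_{T\in\mathcal T}c(T,U\setminus T)+\sum_{v\notin R}w(v,R)g(v).
\]
By \eqref{eq:boundary} and \eqref{eq:mass}, the last sum is at most
$\tau\ell/64+\TV(g)$. The right side is thus at most
\[
           \ell\bigl(\tau/64+114\sqrt{2\lambda b}\bigr)\le\tau\ell/16.
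\]
So the sets with $\TV(\one_Tg)>\tau m(T)$ have total mass at most $\ell/16$.
The others have total mass at least $\ell/16$, and there are at least
$\ell/(16\cdot68)=\ell/K$ of them. For each of these, a superlevel set of
$\one_Tg$ has conductance at most $\tau$.
\end{proof}

Together with \eqref{eq:li}, this proves the upper bound in
\eqref{eq:two-sided}.

\section{Lists and lossless sketches}\label{sec:lists}

We turn to the construction. Let $p$ be a prime, $\F=\F_p$, and $\Gamma=\F^t$.

A \emph{list} in a finite vector space is a subset $A$, regarded as a formal sum
with coefficients in $\F_2$. Thus $A+A'$ is the symmetric difference. For a
linear map $M$, the list $MA$ consists of the points with an odd number of
preimages in $A$. This operation is additive, respects composition of maps, and
satisfies $|MA|\le|A|$.

We need a small family of linear maps that nearly preserve the size of every
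list, including lists much larger than the family. Kalev and
Ta-Shma~\cite{KT} showed that multiplicity codes have this property, following
the algebraic lossless expanders of Guruswami, Umans, and Vadhan~\cite{GUV}.
We give a version of their argument that allows few evaluation points.

Fix positive integers $N,s,h,q$ with $N,h,q\le p$. For $a\le N$, identify $\F^a$
with the polynomials of degree less than $a$. For $x\in[q]=\{1,\ldots,q\}$, viewed
in $\F$, let $J_x$ be the $s\times a$ matrix of the map
\[
                  f\longmapsto\bigl(f(x),f'(x),\ldots,f^{(s-1)}(x)\bigr).
\]
It acts on $a\times r$ matrices by left multiplication.

\begin{lemma}[Lossless sketches]\label{lem:lossless}
If $A\subseteq\F^{a\times r}$ is a list with $q|A|<h^s$, then
\[
          \frac1q\sum_{x\in[q]}|J_xA|\ge\Bigl(1-\frac{2shN}q\Bigr)|A|.
\]
\end{lemma}

\begin{proof}
We may assume $q>shN$ and $A\ne\varnothing$. Identify the row space $\F^r$ with
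the field $\F_{p^r}$. Then $A$ is a set of polynomials over this field of degree
less than $N$, and $J_x$ is given by the same formula.

There are fewer than $h^s$ points $J_xf$ with $x\in[q]$ and $f\in A$. So a nonzero
polynomial $Q_0(Y_0,\ldots,Y_{s-1})$, of degree less than $h$ in each variable,
vanishes at all of them. While $Q_i$ is nonconstant, let $Q_{i+1}$ be its
derivative in the variable of highest index that occurs in it. Since $h\le p$,
this sequence ends at a nonzero constant. Write
$Q_i[f]=Q_i(f,f',\ldots,f^{(s-1)})$, a univariate polynomial of degree less than
$shN$. For $f\in A$, the polynomial $Q_0[f]$ has $q$ roots and hence is zero.
Let $i(f)$ be the least $i$ with $Q_{i+1}[f]\ne0$. Call $f$ \emph{regular at $x$}
if $Q_{i(f)+1}[f](x)\ne0$. Each $f$ is regular at all but at most $shN$ points.

We claim that $J_x$ is injective on the elements regular at $x$. Suppose
$f\ne g$ are regular at $x$ and $J_xf=J_xg$. The index $i(f)$ is the least $i$
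with $Q_{i+1}(J_xf)\ne0$, so $i(f)=i(g)=:i$. Let $Y_j$ be the variable of highest
index in $Q_i$. Taking divided differences in each variable gives
\[
            0=Q_i[f]-Q_i[g]=\sum_{l\le j}C_l\cdot(f-g)^{(l)},
\]
where the $C_l$ are univariate polynomials and $C_j(x)=Q_{i+1}(J_xf)\ne0$.
Let $e$ be the order of vanishing of $f-g$ at $x$. Then $s\le e<p$, and
$(f-g)^{(l)}$ vanishes to order exactly $e-l$. The term $l=j$ has order $e-j$, and
every other term has higher order. The sum is therefore nonzero, a
contradiction.

Each irregular element cancels the image of at most one regular element. So
$|J_xA|$ is at least $|A|$ minus twice the number of elements irregular at $x$.
Average over $x$.
\end{proof}

\begin{definition}
A \emph{view} is a quotient space of $\Gamma$. A linear map $M$ defined on a view
$E$ determines the view $E/\ker M$, which we identify with $M(E)$ and also call
$M$. A \emph{diagram} is a finite set of views with a set of arrows $E\to E'$,
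where each $E'$ is a quotient of $E$. Its \emph{size} is the number of views plus
the number of arrows.

A \emph{section} of a diagram assigns a list $A_E\subseteq E$ to every view, so
that along each arrow $E\to E'$ the quotient map sends $A_E$ to $A_{E'}$. Its
\emph{width} is $\max_E|A_E|$.
\end{definition}

If all the views of a diagram are quotients of $E$, then a list in $E$
\emph{induces} a section by taking images. The sum of two sections is a section.
For each view of dimension at most $N$ we fix an embedding into $\F^N$. The
restrictions of $J_1,\ldots,J_q$ to the view are its \emph{sketches}. They have
dimension at most $s$.

\section{Reducing the dimension of the views}\label{sec:composition}

In the next two lemmas, $N\ge2$ and the parameters satisfy
\begin{equation}\label{eq:parameters}
            q=24shN^2\le p,\qquad 4qL<h^s.
\end{equation}
Put $a=\lceil N^{1/3}\rceil$ and $\eta=1/(12N)$. Lemma~\ref{lem:lossless} then
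applies to all lists of size at most $4L$, with factor $1-\eta$.

\subsection{One view}

\begin{lemma}\label{lem:local}
Let $E$ be a view of dimension at most $N$, and let $\mathcal M$ be a set of
quotients of $E$ of dimension at most $s$. There is a diagram of quotients of $E$
that contains $\mathcal M$, has size at most $4q|\mathcal M|+q^6/2$, and has all
dimensions at most $3sa^2$, such that every section of width at most $L$ is
induced by a list in $E$ of size at most $2L$.
\end{lemma}

\begin{proof}
Embed $E$ in the space of $a\times a^2$ matrices, and write $\gamma$ for an element
of $E$.

\paragraph{The diagram.}
The \emph{row views} are the maps $\gamma\mapsto J_x\gamma$ for $x\in[q]$. They have
dimension at most $\min\{sa^2,N\}$. Draw an arrow from each row view to each of its
$q$ sketches. Let $\mathcal S$ be the resulting family of $q^2$ maps
$E\to\F^s$.

Next we record the computation of one sketch in the presence of another. Fix a
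basis $e_1,\ldots,e_d$ of $E$, let $\gamma_j$ be the coordinates of $\gamma$, and
put $\gamma_{\le j}=\sum_{i\le j}\gamma_ie_i$. For $\sigma,\sigma'\in\mathcal S$,
add the views
\[
 C_{\sigma,j}\gamma=(\sigma\gamma,\gamma_j),\qquad
 D_{\sigma,\sigma',j}\gamma=(\sigma\gamma,\sigma'\gamma_{\le j}),\qquad
 G_{\sigma,\sigma',j}\gamma=(\sigma\gamma,\sigma'\gamma_{\le j-1},\gamma_j),
\]
where $0\le j\le d$ for $D$ and $1\le j\le d$ for $C$ and $G$. Draw arrows from
$G_{\sigma,\sigma',j}$ to $D_{\sigma,\sigma',j-1}$, $D_{\sigma,\sigma',j}$, and
$C_{\sigma,j}$. Draw an arrow from each $C$ and $D$ to $\sigma$, and from
$D_{\sigma,\sigma',d}$ to $\sigma'$.

Call the views $C,D,G$ and the members of $\mathcal S\cup\mathcal M$ \emph{small}.
A small view $M$ is given by at most $3s$ linear functionals. Each functional has
the form $\gamma\mapsto\tr(\gamma R)$ for an $a^2\times a$ matrix $R$. Placing these
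matrices side by side gives a matrix $R_M$ with at most $3sa$ columns such that
$M$ factors through $\gamma\mapsto\gamma R_M$. For each small view, add the views
and arrows
\begin{equation}\label{eq:zigzag}
     M\longleftarrow\gamma R_M\longrightarrow J_x\gamma R_M
                      \longleftarrow J_x\gamma\qquad(x\in[q]).
\end{equation}

All dimensions are at most $3sa^2$. There are at most $|\mathcal M|+5Nq^4$ small
views, and each accounts for at most $3q+6\le4q$ views and arrows. The row views
and the arrows to their sketches add at most $2q^2$. The size is at most
$4q|\mathcal M|+22Nq^5\le4q|\mathcal M|+q^6/2$.

\paragraph{The sketches control the width.}
Consider a section of width at most $4L$, and put
$\kappa=\max_{\sigma\in\mathcal S}|A_\sigma|$. By Lemma~\ref{lem:lossless}, the list
at each row view has size at most $\kappa/(1-\eta)$. The same bound passes to the
views $J_x\gamma R_M$. A second use of Lemma~\ref{lem:lossless} bounds the list at
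$\gamma R_M$, and hence the list at $M$. So the width is at most
\begin{equation}\label{eq:flat}
                      \kappa/(1-\eta)^2\le(1+3\eta)\kappa.
\end{equation}

\paragraph{Halving $\kappa$.}
Suppose $\kappa>0$, and fix $\sigma$ with $|A_\sigma|=\kappa$. Every $u\in A_\sigma$
has an odd number of preimages in the list at each view $C$, $D$, or $G$ with
first index $\sigma$. For each $j$, choose one preimage $(u,\gamma_j^u)$ in the list
at $C_{\sigma,j}$. These coordinates define $\gamma^u\in E$. Let
$B=\sum_{u\in A_\sigma}\{\gamma^u\}$, a list of size at most $\kappa$. We claim that
\begin{equation}\label{eq:halving}
        |A_{\sigma'}+\sigma'B|\le\kappa/2\qquad\text{for all }\sigma'\in\mathcal S.
\end{equation}

Fix $\sigma'$. Call $u\in A_\sigma$ \emph{good} if it has exactly one preimage in
the list at $G_{\sigma,\sigma',j}$ for every $j$. An element that fails for a given
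$j$ has at least three preimages. By \eqref{eq:flat}, at most $3\eta\kappa/2$
elements fail for each $j$. The number $\beta$ of elements that are not good is
thus at most $3\eta N\kappa/2$.

The arrows out of $G_{\sigma,\sigma',j}$ preserve the first component. So a good $u$
also has exactly one preimage in the list at each $C_{\sigma,j}$ and each
$D_{\sigma,\sigma',j}$, and these preimages correspond under the arrows. Its
preimage at $D_{\sigma,\sigma',0}$ is $(u,0)$. If its preimage at
$D_{\sigma,\sigma',j-1}$ is $(u,v)$, then its preimage at $G_{\sigma,\sigma',j}$ is
$(u,v,\gamma^u_j)$, and its preimage at $D_{\sigma,\sigma',j}$ is
$(u,v+\gamma^u_j\sigma'e_j)$. By induction, the list at $D_{\sigma,\sigma',d}$
contains $(u,\sigma'\gamma^u)$ for all $\kappa-\beta$ good elements $u$. By
\eqref{eq:flat} it has at most $3\eta\kappa+\beta$ other elements. Its image under
the second component is $A_{\sigma'}$, so
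\[
       |A_{\sigma'}+\sigma'B|\le3\eta\kappa+2\beta\le6\eta N\kappa=\kappa/2.
\]
This proves \eqref{eq:halving}.

Now start from a section of width at most $L$. Add the section induced by $B$, and
repeat. Each round at least halves $\kappa$, so the lists added have total size at
most $2L$, and the width stays at most $3L$. When $\kappa$ reaches zero, the whole
section is empty by \eqref{eq:flat}. The original section is therefore induced by
the sum of the lists added.
\end{proof}

\subsection{Composition}

\begin{lemma}\label{lem:step}
Let $\mathcal D$ be a diagram with all dimensions at most $N$. There is a diagram
$\mathcal D'$ with all dimensions at most $3sa^2$, of size at most $q^6$ times that
of $\mathcal D$, which contains all views of $\mathcal D$ of dimension at most $s$
and has the following property. For every section $A'$ of $\mathcal D'$ of width at
most $L$, there is a section $A$ of $\mathcal D$ of width at most $2L$ such that each
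list of $A'$ is the image of a list of $A$ under a quotient map.
\end{lemma}

\begin{proof}
For a view $E$ of $\mathcal D$, let $\mathcal M_E$ consist of the sketches of $E$, the
sketches of $E'$ for each arrow $E\to E'$, and $E$ itself if $\dim E\le s$. Let
$\mathcal D'$ be the union of the diagrams given by Lemma~\ref{lem:local} for the
pairs $(E,\mathcal M_E)$. The size grows by a factor of at most
$4q(q+1)+q^6/2\le q^6$.

Given $A'$, Lemma~\ref{lem:local} provides for each $E$ a list $A_E$ of size at most
$2L$ that induces $A'$ on the diagram of $E$. Consider an arrow $E\to E'$. Each
sketch of $E'$ belongs to the diagrams of both $E$ and $E'$. So the sum of $A_{E'}$
and the image of $A_E$ is a list in $E'$, of size at most $4L$, whose image under
every sketch is empty. By Lemma~\ref{lem:lossless} this list is empty. Hence the
lists $A_E$ form a section.
\end{proof}

From now on, for a list $A\subseteq\Gamma$, we write $A_E$ for its image in the view
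$E$.

\begin{proposition}\label{prop:test}
For every integer $t>2^{100}$ there are a prime $p$, a set $\mathcal V$ of views of
$\Gamma=\F_p^t$ that includes the $t$ coordinate maps, and a probability
distribution $\nu$ on $\mathcal V$ of full support, such that
$\sum_{E\in\mathcal V}|E|\le t^C$ for an absolute constant $C$, and the weight
\[
                       \wt(A)=\sum_{E\in\mathcal V}\nu_E|A_E|
\]
has the following properties.
\begin{enumerate}
\item[\textup{(i)}] If $|A|\le16t$, then $\wt(A)\ge|A|/4$.
\item[\textup{(ii)}] If $A$ is any list with $\wt(A)\le t$, then some list $A'$ with
$|A'|\le4\wt(A)$ has $A'_E=A_E$ for all $E\in\mathcal V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $N_*=2^{100}$ and $\Theta=t^{200}$, and choose a prime $p$ with
$\Theta<p\le2\Theta$.

\paragraph{The initial diagram.}
Take the sketches of $\Gamma$ with parameters $N=t$, $s=100$,
$h=\lceil\Theta^{1/25}\rceil$, and $q_*=400ht\le\Theta$, and call them
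$J_1^*,\ldots,J_{q_*}^*$. By Lemma~\ref{lem:lossless},
\begin{equation}\label{eq:initial}
     \frac1{q_*}\sum_x|J_x^*A|\ge|A|/2\qquad\text{whenever }|A|\le\Theta^2.
\end{equation}
Let $\mathcal D_0$ consist of $\Gamma$, these sketches, and the coordinate maps, with
an arrow from $\Gamma$ to each of the others. Its size is at most
$1+2t+2q_*\le t^{10}$.

\paragraph{The iteration.}
Let $N_0=t$ and $N_{i+1}=\lfloor N_i^{4/5}\rfloor$, and let $r$ be the first index
with $N_r\le N_*$. For $i<r$, put
\[
 s_i=\lceil N_i^{1/12}\rceil,\qquad h_i=\lceil\Theta^{4/s_i}\rceil,\qquad
 q_i=24s_ih_iN_i^2\le N_i^3\,\Theta^{4/s_i}.
\]
Since $N_{i+1}\le2^{-20}N_i$ for $i<r$, we have $2^r\le t$ and
$\sum_{i<r}1/s_i\le2N_*^{-1/12}\le1/100$. Also $\prod_{i<r}N_i\le t^5$. Hence
\begin{equation}\label{eq:product}
                   \prod_{i<r}q_i^6\le t^{90}\,\Theta^{1/4}=t^{140}.
\end{equation}
In particular $q_i\le\Theta$, so \eqref{eq:parameters} holds at step $i$ for every
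$L\le\Theta^2/4$. Let $\mathcal D_{i+1}$ be obtained from $\mathcal D_i$ by
Lemma~\ref{lem:step}; that construction does not depend on $L$. Its dimensions are
at most
\[
            3s_i\lceil N_i^{1/3}\rceil^2\le24N_i^{3/4}\le N_i^{4/5},
\]
and hence at most $N_{i+1}$. Since $s_i\ge100$, the coordinate maps and the views
$J_x^*$ survive every step.

Let $\mathcal V$ be the set of views of $\mathcal D_r$. By \eqref{eq:product},
$|\mathcal V|\le t^{150}\le\Theta$. Each view has at most $(2\Theta)^{N_*}$ elements,
so $\sum_E|E|\le t^C$. Let $\nu$ be the average of the uniform distribution on
$\mathcal V$ and the law of $J_x^*$ for uniform $x$. By \eqref{eq:initial},
$\wt(A)\ge|A|/4$ whenever $|A|\le\Theta^2$. This includes (i).

\paragraph{Decoding.}
If $\wt(A)\le t$, then $A$ induces a section of $\mathcal D_r$ of width at most
$2t\Theta$. Apply Lemma~\ref{lem:step} $r$ times to obtain sections of
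$\mathcal D_{r-1},\ldots,\mathcal D_0$. All their widths are at most
$2^{r+1}t\Theta\le\Theta^2/4$. Let $A'$ be the list at $\Gamma$ in the last of these
sections. It induces the section of $\mathcal D_0$, and therefore, one step at a
time, the sections of $\mathcal D_1,\ldots,\mathcal D_r$. So $A'_E=A_E$ on
$\mathcal V$. Since $|A'|\le\Theta^2$, we conclude that
$|A'|\le4\wt(A')=4\wt(A)$.
\end{proof}

\section{Necessity of a power of \texorpdfstring{$\log n$}{log n}}
\label{sec:lower}

We pass from the test to a Cayley graph by the method of \cite{BGHMRS}. We use
Bonami's inequality~\cite{Bonami}: a polynomial $f$ of degree at most $d$ in
independent uniform signs satisfies $\norm f_4\le3^{d/2}\norm f_2$.
In this section, norms and inner products of functions use the uniform probability
measure.

\begin{proof}[Proof of Theorem~\ref{thm:code}]
A graph with the two stated properties for one value of $t$ has them for all
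smaller values. After increasing $C$, we may thus assume $t>2^{100}$.
Take $\Gamma,\mathcal V,\nu$ from Proposition~\ref{prop:test}. For $E\in\mathcal V$
and $z\in E$, let $Y_{E,z}:\Gamma\to\F_2$ be the indicator of the preimage of $z$.
The vertex set is the $\F_2$-span $\mathcal Y$ of these functions, which has at most
$2^{t^C}$ elements. Let $\xi\in\mathcal Y$ be the random sum that includes each
$Y_{E,z}$ independently with probability $(1-e^{-\eps\nu_E})/2$. Put
$w_{YY'}=\Prob[\xi=Y+Y']$. All degrees equal one. Let $P$ be the transition
operator.

Every character of $\mathcal Y$ has the form
$\chi_A(Y)=(-1)^{\sum_{\gamma\in A}Y(\gamma)}$ for a list $A\subseteq\Gamma$. We have
$\chi_A(Y_{E,z})=-1$ exactly when $z\in A_E$. So $\chi_A$ depends only on the lists
$A_E$, and
\[
                         P\chi_A=e^{-\eps\wt(A)}\chi_A.
\]
By Proposition~\ref{prop:test}(i), $\chi_A$ is nontrivial when $1\le|A|\le16t$. Thus
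the signs $\chi_{\{\gamma\}}(Y)$ are $16t$-wise independent for uniform $Y$. In
particular they are $p^t\ge2^t$ distinct characters. Each has weight one, so
$\lambda_{2^t}\le1-e^{-\eps}\le\eps$.

For real $0\le j\le t$, let $\Pi_j$ project onto the characters of weight at most
$j$. By Proposition~\ref{prop:test}(ii), a function $f$ in its range is a polynomial
of degree at most $4j$ in the signs $\chi_{\{\gamma\}}$. Its second and fourth moments
are the same as for fully independent signs, so $\norm f_4\le9^j\norm f_2$. For
$f=\Pi_j\one_S$, H\"older's inequality gives
$\norm f_2^2=\ip{\one_S}f\le\mu(S)^{3/4}9^j\norm f_2$. Hence
\[
 1-\varphi(S)=\frac{\ip{\one_S}{P\one_S}}{\mu(S)}
              \le81^j\mu(S)^{1/2}+e^{-\eps j}.
\]
Let $\delta=\max\{\mu(S),2^{-t}\}$ and $j=\frac1{20}\log(1/\delta)\le t$. As
$\log81<5$, the right side is at most
$\delta^{1/4}+\delta^{\eps/20}\le2\delta^{\eps/20}$.
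\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:two-sided}]
Let $C$ be the constant of Theorem~\ref{thm:code}, and let $t\ge1$ be the largest
integer with $2^t\le k$ and $2^{t^C}\le n/2$. It suffices to show that
$\Phi(n,k)\ge\sqrt{t/160}$.

If $t<40$, use one edge together with $k-2$ isolated loops. This graph has
$\varphi_k=1$ and $\lambda_k=2$.

If $t\ge40$, let $G_0$ be the graph of Theorem~\ref{thm:code} with $\eps=40/t$. Form
$G$ by adding $k-2^t$ isolated vertices with loops. Then $G$ has at most $n$
vertices, and $\lambda_k(G)=\lambda_{2^t}(G_0)\le40/t$. Of any $k$ disjoint nonempty
sets, at least $2^t$ lie inside $G_0$. One of these has measure at most $2^{-t}$ in
$G_0$, and its conductance is at least $1/2$ by \eqref{eq:profile}. So
$\varphi_k(G)\ge1/2$. This forces $\lambda_k(G)>0$, and the ratio is at least
$\sqrt{t/160}$.
\end{proof}

A unique game is a distribution on constraints $(u,v,\pi)$, where $\pi$ is a
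bijection from the labels of $u$ to the labels of $v$. Its value is the largest
probability with which a labeling satisfies a random constraint. In the
semidefinite relaxation, the labels $i$ of each variable $u$ receive pairwise
orthogonal vectors $x_{u,i}$ whose sum is a unit vector independent of $u$. The
objective is $\Ex\sum_i\ip{x_{u,i}}{x_{v,\pi(i)}}$. We apply the quotient
construction of \cite{KV} to our graph.

\begin{proof}[Proof of Corollary~\ref{cor:games}]
Keep the notation of the proof of Theorem~\ref{thm:code}. Take $t$ maximal with
$2^{t^C}\le n/2$, and put $\eps=t^{-1/2}$. The coordinate maps are views, so
$\mathcal Y$ contains the span $\mathcal Z$ of the $t$ indicators of the sets
$\{\gamma:\gamma_j=1\}$. Restriction to $\{0,1\}^t\subseteq\Gamma$ identifies
$\mathcal Z$ with the $2^t$ linear functions on $\F_2^t$.

The variables are a left and a right copy of each coset of $\mathcal Z$ in
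$\mathcal Y$, and the labels of a coset are its elements. To sample a constraint, draw
a uniform $Y$ and an independent $\xi$. Join the left coset $Y+\mathcal Z$ to the right
coset $Y+\xi+\mathcal Z$ by the bijection that adds $\xi$. A labeling is a pair of
transversals $S,S'$, each of measure $2^{-t}$, and its value is
$2^t\ip{\one_S}{P\one_{S'}}$. Since $P$ is positive semidefinite, Cauchy--Schwarz and
\eqref{eq:profile} bound this by $2^{1-\sqrt t/20}$.

For $Y\in\mathcal Y$, let $u_Y=2^{-t/2}((-1)^{Y(\gamma)})_{\gamma\in\{0,1\}^t}$. The
vectors from one coset form an orthonormal basis. Give the label $Y$ the vector
$2^{-t/2}u_Y\otimes u_Y$. Within a coset these vectors are orthogonal, and their sum
is $2^{-t/2}$ times the identity tensor. So the solution is feasible, and its
objective is
\[
 \Ex\Bigl(2^{-t}\sum_{\gamma\in\{0,1\}^t}(-1)^{\xi(\gamma)}\Bigr)^2
            \ge e^{-2\eps}\ge1-2t^{-1/2}.
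\]
The corollary follows because $t=\Omega((\log n)^{1/C})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS}
S.~Arora, B.~Barak, and D.~Steurer.
Subexponential algorithms for unique games and related problems.
\emph{J. ACM} 62(5), 2015.

\bibitem{AS}
S.~Arora and S.~Safra.
Probabilistic checking of proofs: a new characterization of NP.
\emph{J. ACM} 45(1), 1998.

\bibitem{BGHMRS}
B.~Barak, P.~Gopalan, J.~H\aa stad, R.~Meka, P.~Raghavendra, and D.~Steurer.
Making the long code shorter, with applications to the Unique Games Conjecture.
arXiv:1111.0405, 2011.

\bibitem{Bonami}
A.~Bonami.
\'Etude des coefficients de Fourier des fonctions de $L^p(G)$.
\emph{Ann. Inst. Fourier} 20(2), 1970.

\bibitem{CMM}
M.~Charikar, K.~Makarychev, and Y.~Makarychev.
Near-optimal algorithms for unique games.
\emph{STOC}, 2006.

\bibitem{GT}
A.~Gupta and K.~Talwar.
Approximating unique games.
\emph{SODA}, 2006.

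\bibitem{GUV}
V.~Guruswami, C.~Umans, and S.~Vadhan.
Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes.
\emph{J. ACM} 56(4), 2009.

\bibitem{KT}
I.~Kalev and A.~Ta-Shma.
Unbalanced expanders from multiplicity codes.
\emph{RANDOM}, 2022.

\bibitem{KV}
S.~Khot and N.~Vishnoi.
The unique games conjecture, integrality gap for cut problems and embeddability
of negative-type metrics into $\ell_1$.
\emph{J. ACM} 62(1), 2015.

\bibitem{Lau}
L.~C. Lau.
Book manuscript, Section~7.7, as cited in \cite{Li}.

\bibitem{LOT}
J.~R. Lee, S.~Oveis Gharan, and L.~Trevisan.
Multi-way spectral partitioning and higher-order Cheeger inequalities.
\emph{J. ACM} 61(6), 2014. arXiv:1111.1055.

\bibitem{Li}
Y.~Li.
A sharp higher-order Cheeger inequality.
arXiv:2609.35369, 2026.

\bibitem{LRTV}
A.~Louis, P.~Raghavendra, P.~Tetali, and S.~Vempala.
Many sparse cuts via higher eigenvalues.
\emph{STOC}, 2012. arXiv:1111.0965.

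\bibitem{LFKN}
C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan.
Algebraic methods for interactive proof systems.
\emph{J. ACM} 39(4), 1992.

\end{thebibliography}

\end{document}
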